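\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\fE}{{\mathfrak E}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fU}{{\mathfrak U}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ld}{\lambda}
\newcommand{\sm}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
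\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{hypo}[thm]{Property}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Criteria for Krylov--Safonov estimates]
{Necessary and sufficient conditions for Krylov--Safonov estimates for fully nonlinear integro-differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the elliptic classes of symmetric L\'evy operators that admit a Krylov--Safonov theory. The L\'evy measures may be singular, and no order or scaling law is prescribed. The H\"older estimate for equations with measurable coefficients holds for a class if and only if it holds for all its blow-ups. The weak Harnack inequality holds if and only if it holds for the blow-ups along which the absolutely continuous part of the L\'evy measure disappears. Each estimate is also equivalent to the existence, for every such blow-up, of finitely many barrier functions at a single scale. As an application, both estimates hold for the sum of a regularly varying L\'evy measure, which may be singular, and a rough kernel with no lower bound. The constants stay bounded as the order tends to $2$.
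\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction}

Let $\fL$ be a class of L\'evy operators. A solution of a Bellman or Isaacs equation
$$\inf_\beta\sup_\alpha\cL_{\alpha\beta}u=f,\qquad \cL_{\alpha\beta}\in\fL,$$
and a solution of a linear equation $\cL_xu(x)=f(x)$ with $\cL_x\in\fL$, both satisfy two inequalities for the extremal operators of $\fL$. This paper is about the following question. \emph{For which classes $\fL$ do these inequalities imply a H\"older estimate, and for which classes do supersolutions satisfy a weak Harnack inequality?}

For uniformly elliptic second-order operators both estimates are due to Krylov and Safonov \cite{KS}. Kernels comparable to $|y|^{-n-\sm}$ were treated by Bass and Levin \cite{BL} and Silvestre \cite{Si}, and Caffarelli and Silvestre \cite{CS} obtained constants that are uniform as $\sm\to2$. Kassmann and Mimica \cite{KM} and Kim, Kim and Lee \cite{KKL} replaced the power by a regularly varying function; see also \cite{KL}. Schwab and Silvestre \cite{SS} only need the lower bound for the kernel on a fixed portion of each annulus. All these results use a lower bound for the density of the L\'evy measure. Such a bound can be dropped if there is a uniformly elliptic second-order part \cite{CM}.

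Less is known for singular L\'evy measures. Bass and Chen \cite{BC} proved H\"older continuity for equations driven by independent stable processes when the coefficients are continuous. Fern\'andez-Real and Ros-Oton \cite{FR2} proved it for general measures when the coefficients have small oscillation; see also \cite{FR1}. Very recently Hao and Zhang \cite{HZ} proved a Krylov estimate for kinetic jump processes whose L\'evy measure is comparable to a fixed, possibly singular, stable one, under an integral condition on the radial behavior of the intensity. They also announced Krylov--Safonov estimates in that setting. An estimate of this type cannot be the general explanation. Indeed, Jiang and Xu \cite{JX} showed that the Aleksandrov--Bakelman--Pucci estimate with an integral norm fails for kernels comparable to $|y|^{-n-\sm}$, where the H\"older estimate is true; see also \cite{Fo}.

These works give sufficient conditions for particular classes. We give conditions that are necessary and sufficient for an arbitrary elliptic class. Both estimates turn out to be decided at one finite resolution, where a power of the resolution may be lost. It follows that they are stable under weak perturbations of the kernels, and that they depend only on the blow-ups of the class. For the weak Harnack inequality, the operators that keep an absolutely continuous part may be ignored altogether.

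\subsection{Integro-differential operators}

A \emph{L\'evy operator} will always be a symmetric one,
$$\cL u(x)=\tr\bigl(AD^2u(x)\bigr)+\int_{\R^n}\mu(u,x,y)\,K(dy),$$
where $\mu(u,x,y):=u(x+y)+u(x-y)-2u(x)$. The matrix $A$ is nonnegative, and $K$ is a symmetric measure on $\R^n\setminus\{0\}$ that integrates $\min(1,|y|^2)$. The symbol of $\cL$ is
$$\psi_\cL(\xi):=\langle A\xi,\xi\rangle+2\int(1-\cos\xi\cdot y)\,K(dy).$$
We measure the strength of $\cL$ at scale $r$ by Pruitt's function \cite{Pr},
$$h_\cL(r):=\frac{\tr A}{r^2}+\int\min\Bigl(1,\frac{|y|^2}{r^2}\Bigr)K(dy).$$
It takes over the role of the regularly varying function of \cite{KKL}, but it may differ from one operator to another. We fix $\ld\in(0,1]$ and make one standing assumption.

\begin{hypo}[Ellipticity]\label{hypo-E}
For all $r>0$ and all unit vectors $e$,
$$\langle Ae,e\rangle+\int_{|y|\le r}(y\cdot e)^2K(dy)\ge\ld\,r^2h_\cL(r).$$
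\end{hypo}

\begin{example}
With a suitable $\ld$, Property \ref{hypo-E} is satisfied by the following operators and by their sums.
\begin{enumerate}[(a)]
\item Uniformly elliptic second-order operators.
\item The operators of \cite{CS} and \cite{KKL}. Here $\ld$ stays positive as $\sm\to2$.
\item The general elliptic operators of order $\sm$ of \cite{FR1,FR2}, for which $K(B_{2r}\setminus B_r)\le Cr^{-\sm}$ and $\int_{B_r}(y\cdot e)^2K(dy)\ge cr^{2-\sm}$.
\end{enumerate}
\end{example}

Let $\fE$ be the set of operators with Property \ref{hypo-E}, normalized by $h_\cL(1)=1$. We give $\fE$ the topology of pointwise convergence of symbols. A \emph{class} is any subset $\fL\subset\fE$, and its extremal operators are
$$\cM^-_\fL u:=\inf_{\cL\in\fL}\cL u,\qquad\cM^+_\fL u:=\sup_{\cL\in\fL}\cL u.$$
For $r>0$, let $\cL^r\in\fE$ be the operator with symbol $\psi_\cL(\xi/r)/h_\cL(r)$, and put $\fL^r:=\{\cL^r:\cL\in\fL\}$. Then $\cL^r$ has L\'evy measure $K(r\,\cdot)/h_\cL(r)$, and
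\begin{equation}\label{eq-scale}
\cL[w(\cdot/r)](x)=h_\cL(r)\,(\cL^rw)(x/r),\qquad h_{\cL^r}(s)=\frac{h_\cL(rs)}{h_\cL(r)}.
\end{equation}
To keep track of uniformity, for instance in the order, we work with a family $\sF$ of classes. A single class is regarded as a family with one member.

\begin{definition}[The two estimates]
The family $\sF$ satisfies the \emph{weak Harnack inequality} (W) if there are $p,C>0$ with the following property. If $\fL\in\sF$, $0<R\le1$, $C_0\ge0$, $u\ge0$ in $\R^n$ and $\cM^-_{\fL^R}u\le C_0$ in $B_2$, then
$$\|u\|_{L^p(B_1)}\le C\Bigl(\inf_{B_1}u+C_0\Bigr).$$
It satisfies the \emph{H\"older estimate} (H) if there are $\alpha,C>0$ such that
$$[u]_{\alpha,B_1}\le C\Bigl(\sup_{\R^n}|u|+C_0\Bigr)$$
whenever $\fL\in\sF$, $0<R\le1$, and $u$ is bounded with $\cM^-_{\fL^R}u\le C_0$ and $\cM^+_{\fL^R}u\ge-C_0$ in $B_2$.
\end{definition}

The inequalities are meant in the viscosity sense. By \eqref{eq-scale}, these are the usual scale invariant estimates in $B_{2R}$, with the right-hand side measured in units of $h_\cL(R)$. We shall see that (W) implies (H).

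\begin{definition}[Blow-ups]
Let $\fL_j\in\sF$ and $r_j\to0$. The corresponding \emph{blow-up} of $\sF$ is the class of all limits of convergent sequences $\cL_j\in\fL_j^{r_j}$. The \emph{singular blow-up} consists of the limits of those sequences for which $k_{\cL_j}\to0$ locally in measure. Here $k_\cL$ is the density of the absolutely continuous part of the L\'evy measure of $\cL$.
\end{definition}

A singular blow-up may be empty. The empty class is understood to satisfy all the conditions in this paper.

Let $Q:=[-\frac12,\frac12)^n$, and let $\cD_N$ be the collection of its dyadic subcubes of side $2^{-N}$, $N\ge1$. A \emph{weight of generation $N$} is a function $a\ge0$ that is constant on each cube of $\cD_N$ and vanishes outside $Q$.

\begin{definition}[Barrier conditions]
A \emph{barrier} for such a weight, relative to a class $\fL$, is a function $0\le w\in C^2_c(\R^n)$ with
\begin{equation}\label{eq-barrier}
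\cL w\ge\one_Q-h_\cL(2^{-N})\,a\quad\text{in }\R^n,\qquad\text{for all }\cL\in\fL.
\end{equation}
We consider two conditions on $\fL$.
\begin{itemize}
\item[(BW)] For some $N$, every weight $a$ of generation $N$ with $\exp\int_Q\log a\ge\frac18$ has a barrier.
\item[(BH)] For some $N$ and every union $S$ of cubes of $\cD_N$, at least one of the weights $\frac18\one_S$ and $\frac18\one_{Q\setminus S}$ has a barrier.
\end{itemize}
\end{definition}

For operators of order $\sm$, the factor $h_\cL(2^{-N})$ in \eqref{eq-barrier} is of size $2^{N\sm}$. This is the loss that we can afford. Both conditions reduce to finitely many barriers; see the proof of Lemma \ref{lem-open}.

\subsection{Main results}

\begin{thm}[Weak Harnack inequality]\label{thm-W}
For any family $\sF$ of classes, the following are equivalent.
\begin{enumerate}[(a)]
\item $\sF$ satisfies {\rm(W)}.
\item Every singular blow-up of $\sF$ satisfies {\rm(W)}.
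\item Every singular blow-up of $\sF$ satisfies {\rm(BW)}.
\end{enumerate}
\end{thm}

\begin{thm}[H\"older estimate]\label{thm-H}
For any family $\sF$ of classes, the following are equivalent.
\begin{enumerate}[(a)]
\item $\sF$ satisfies {\rm(H)}.
\item Every blow-up of $\sF$ satisfies {\rm(H)}.
\item Every blow-up of $\sF$ satisfies {\rm(BH)}.
\end{enumerate}
\end{thm}

In (b) and (c), the constants and the integer $N$ may depend on the blow-up. No rate of convergence to the blow-up is required.

\begin{cor}[Stability]\label{cor-open}
Let $\fB$ be a class with $\fB^r=\fB$ for all $r>0$. Then $\fB$ satisfies {\rm(W)} if and only if it satisfies {\rm(BW)}. In that case $\fB$ has a neighborhood $\fU$ in $\fE$ such that the family of all classes $\fL$ with $\fL^r\subset\fU$ for $0<r\le1$ satisfies {\rm(W)}. The same is true with {\rm(H)} and {\rm(BH)} in place of {\rm(W)} and {\rm(BW)}.
\end{cor}

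Operators that are close in $\fE$ may have different orders and mutually singular L\'evy measures.

Regular variation is exactly the kind of hypothesis that identifies blow-ups. Theorem \ref{thm-W} shows that it is only needed for the singular part of the L\'evy measure. To state this, fix $\Lambda\ge1$ and a nondecreasing function $\kappa\ge0$ with $\kappa(0+)=0$.

\begin{hypo}\label{hypo-R}
Let $\sm\in(0,2]$. The operator $\cL\in\fE$ is a sum $\cL'+\cL''$ of two L\'evy operators, and $\cL'$ is a pure jump operator whose L\'evy measure has a density $k$. Moreover:
\begin{enumerate}[(a)]
\item $\int_{rG}k\,dy\le\kappa(|G|)\,h_\cL(r)$ for $0<r\le1$ and all Borel sets $G\subset B_1\setminus B_{1/2}$;
\item $\int_{B_{sr}}|y|^2k\,dy\le\Lambda s^{(2-\sm)/2}r^2h_\cL(r)$ for $0<r,s\le1$;
\item $|\psi_{\cL''}(t\xi)-t^\sm\psi_{\cL''}(\xi)|\le\kappa(1/|\xi|)\,h_\cL(1/|\xi|)$ for $1\le t\le2$ and $|\xi|\ge1$.
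\end{enumerate}
\end{hypo}

Conditions (a) and (b) are upper bounds for $k$, and (c) says that $\cL''$ varies regularly with index $\sm$. Neither $\cL'$ nor $\cL''$ has to be elliptic.

\begin{thm}[Uniform estimates for regularly varying measures]\label{thm-RV}
Let $\fL_\sm$ be the class of all operators with Property \ref{hypo-R}. The family $\{\fL_\sm:0<\sm\le2\}$ satisfies {\rm(W)} and {\rm(H)}, with constants that depend only on $n,\ld,\Lambda$ and $\kappa$.
\end{thm}

\begin{remark}
(i) For $\sm<2$, the theorem covers elliptic operators whose L\'evy measure is
$$\omega(d\theta)\,\frac{dt}{t^{1+\sm}}+k(y)\,dy,\qquad y=t\theta,\qquad0\le k(y)\le\frac{C}{|y|^{n+\sm}}.$$
The measure $\omega$ on the sphere may be singular, and both $\omega$ and $k$ may depend on the point in any way. Slowly varying factors can be included.

(ii) For $\sm=2$, condition (b) is automatic. The theorem then covers elliptic operators with a diffusion part and a kernel $k(y)\le Ch_\cL(|y|)|y|^{-n}$, where $h_\cL$ and the order may change from point to point. This contains the H\"older estimates of \cite{CS} and \cite{KKL}, including their uniformity as the order tends to $2$.

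(iii) Property \ref{hypo-E} alone does not imply (H); see Appendix \ref{sec-example}. So the conditions in Theorems \ref{thm-W} and \ref{thm-H} are true restrictions.

(iv) Our constants come from compactness and are not explicit. We do not decide whether (H) implies (W). We also make no claim about the full Harnack inequality, which can fail for a single stable operator with a singular L\'evy measure \cite{BSz,BC}.
\end{remark}

The earlier result closest in spirit to Theorem \ref{thm-W} is the quasi-Harnack inequality of De Silva and Savin \cite{DS}. They combine a measure estimate at one small scale with comparison against second-order test functions, and they recover in this way the uniformity in \cite{CS}. Here the operators need not be close to second-order ones, and the conditions are necessary as well. Theorem \ref{thm-RV} also requires (W) for stable operators. The closest result to that step is \cite{HZ}. Our proof of it is different and adapts the argument of Allard \cite{Al} and De Philippis and Rindler \cite{DR}.

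Section \ref{sec-visc} collects what we need about viscosity solutions. In Section \ref{sec-suff} we derive the estimates by superposing barriers along a tree of cubes. Section \ref{sec-nec} proves the converse and completes the proofs of Theorems \ref{thm-W} and \ref{thm-H} and Corollary \ref{cor-open}. Theorem \ref{thm-RV} is proved in Section \ref{sec-RV}.

\section{Viscosity solutions}\label{sec-visc}

We write $C_b^2$ for the $C^2$ functions on $\R^n$ that are bounded together with their first and second derivatives. For a cube $P$, we denote by $x_P$ its center and by $tP$ the concentric cube dilated by $t$.

\begin{definition}[Viscosity solution]
Let $u$ be bounded below in $\R^n$ and lower semicontinuous in an open set $U$. We say that $\cM^-_\fL u\le C_0$ in $U$ if $\cM^-_\fL\vp(x)\le C_0$ whenever $\vp\in C^2_b$ and $u-\vp$ attains its minimum over $\R^n$ at $x\in U$. If $C_0=0$, we call $u$ a \emph{supersolution} for $\fL$. The inequality $\cM^+_\fL u\ge-C_0$ means $\cM^-_\fL(-u)\le C_0$.
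\end{definition}

Functions that satisfy these inequalities in the sense of \cite{CS,KKL} also satisfy them in this sense. We often use that $|\cL w|\le4\|w\|_{C^2}$ for $\cL\in\fE$, and that $\cL w(x)\ge0$ if $w$ has a global minimum at $x$.

\begin{lemma}\label{lem-compact}
\begin{enumerate}[(a)]
\item For $\cL\in\fE$, $r>0$ and $t\ge1$, we have $t^{-2}h_\cL(r)\le h_\cL(tr)\le t^{-2\ld}h_\cL(r)$.
\item The space $\fE$ is compact and metrizable. The maps $\cL\mapsto h_\cL(r)$ and $\cL\mapsto\cL^r$ are continuous, and so is $(\cL,x)\mapsto\cL w(x)$ for $w\in C^2_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $h=h_\cL$ is locally Lipschitz, and for almost every $r$,
$$-rh'(r)=2r^{-2}\Bigl(\tr A+\int_{|y|\le r}|y|^2K(dy)\Bigr)\in[2\ld h(r),2h(r)].$$
This gives (a).

For (b), write $A=\sum a_ie_i\otimes e_i$ with orthonormal $e_i$. Define a probability measure $\nu$ on $S^{n-1}\times[0,\infty)$ as $\min(1,|y|^2)K(dy)$ in polar coordinates $y=t\theta$, plus $\sum a_i\delta_{(e_i,0)}$. Then
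$$\cL w(x)=\int\frac{\mu(w,x,t\theta)}{\min(1,t^2)}\,d\nu,$$
where the integrand equals $\partial_{\theta\theta}w(x)$ at $t=0$. The integrand is bounded and jointly continuous. Likewise $h_\cL(r)$ and $\psi_\cL(\xi)$ are integrals of bounded continuous functions. By (a) the measures $\nu$ are tight, so every sequence has a weakly convergent subsequence. The limit defines a L\'evy operator. It has Property \ref{hypo-E}, because the left side of that inequality is upper semicontinuous in $\nu$. Since the symbol determines the operator, (b) follows, with the metric $\sup_\xi|\psi_\cL(\xi)-\psi_{\tilde\cL}(\xi)|/(1+|\xi|^3)$.
\end{proof}

In particular, if $u$ is a supersolution for $\fL$, then $u(z+r\,\cdot)$ is a supersolution for $\fL^r$. If $\cM^-_\fL u\le C_0$ and $r\le1$, then $\cM^-_{\fL^r}[u(z+r\,\cdot)]\le r^{2\ld}C_0$.

\begin{lemma}[Comparison]\label{lem-comp}
For each $R\ge1$ there is $0\le\zeta_R\in C^2_b$ with $\cL\zeta_R\le-1$ in $B_R$ for all $\cL\in\fE$. Moreover:
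\begin{enumerate}[(a)]
\item If $\cM^-_\fL u\le C_0$ in $B_R$, then $u+C_0\zeta_R$ is a supersolution in $B_R$.
\item Let $u\ge0$ be a supersolution for $\fL$ in $B_R$, and let $\Psi\in C^2_c(B_R)$ and $\eta\ge0$. Suppose that $\cM^-_\fL\Psi\ge-\eta$ at every point where $\Psi>u$. Then $\Psi\le u+\eta\zeta_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(x):=g_0(|x|^2/R^2)$, where $g_0$ is smooth and nondecreasing, $g_0(t)=t$ for $t\le16$, and $g_0$ is constant for large $t$. For $x\in B_R$ we have $\mu(g,x,y)=2|y|^2/R^2$ if $|y|\le3R$, and $\mu(g,x,y)\ge0$ otherwise. Hence $\cL g\ge2\ld h_\cL(R)\ge2\ld R^{-2}$ in $B_R$. Take $\zeta_R:=R^2(\sup g-g)/\ld$.

Part (a) is immediate from the definition. If (b) fails, then for some $\eta'>\eta$ the function $u+\eta'\zeta_R-\Psi$ has a negative global minimum. It is attained at a point $x\in\supp\Psi$ with $\Psi(x)>u(x)$. There $0\ge\cM^-_\fL(\Psi-\eta'\zeta_R)(x)\ge\eta'-\eta$, which is absurd.
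\end{proof}

The next barrier works for all of $\fE$ at once; compare \cite[Section 9]{CS}.

\begin{lemma}[Barrier function]\label{lem-univ}
Let $0<\tau<R$ and let $S\subset B_R$ be compact.
\begin{enumerate}[(a)]
\item There are $C>0$ and $0\le w\in C^2_c(B_R)$, with $w\ge1$ on $S$, such that $\cL w\ge\one_S-C\one_{B_\tau}$ in $\R^n$ for all $\cL\in\fE$.
\item If $u\ge0$ is a supersolution in $B_R$ for some class and $u\ge1$ in $B_\tau$, then $u\ge c$ on $S$. The constant $c>0$ depends only on $n,\ld,\tau,R$ and $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq-scale}, for (a) it is enough to show that $b(x):=(1-|x|^2)_+^q$ satisfies $\cL b\ge b$ for $|x|\ge\tau$ when $q$ is large. This is clear for $|x|\ge1$. Choose an integer $M\ge2$ with $\ld\tau^2M^2\ge2$, and let $q:=4M^2$. For $\tau\le|x|<1$ put $d:=1-|x|^2$ and $s:=Md/q\le1$. If $|y|\le s$, then
$$b(x\pm y)=b(x)(e\mp t)^q,\qquad e:=1-\frac{|y|^2}d\ge1-\frac1{4q},\qquad t:=\frac{2x\cdot y}d\in\Bigl[-\frac14,\frac14\Bigr].$$
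Since $(e+t)^q+(e-t)^q\ge2e^q+q(q-1)e^{q-2}t^2$, we get
$$\frac{\mu(b,x,y)}{b(x)}\ge\frac{2q^2(x\cdot y)^2}{d^2}-\frac{2q|y|^2}d.$$
The same bound then holds for $\langle D^2b(x)y,y\rangle/b(x)$ and all $y$. For $|y|>s$ we use $\mu(b,x,y)\ge-2b(x)$. Property \ref{hypo-E} at radius $s$ now gives
$$\frac{\cL b(x)}{b(x)}\ge h_\cL(s)\Bigl(2\ld\tau^2M^2-\frac{2M^2d}q-2\Bigr)\ge1.$$
For (b), apply Lemma \ref{lem-comp}(b) to $\Psi=w/\sup w$.
\end{proof}

Finally, we fix $0\le w_0\in C^\infty_c(B_{1/4})$ that is positive on $\overline B_{1/8}$ and so small that
\begin{equation}\label{eq-w0}
\cL w_0\ge-\one_{B_{1/4}}\ge-\one_Q\qquad\text{for all }\cL\in\fE.
\end{equation}

\section{Regularity estimates from barriers at one scale}\label{sec-suff}

\subsection{Power decay of super-level sets}

The first reduction is classical.

\begin{lemma}\label{lem-growth}
Suppose that there are $R\ge1$ and $r_0,\delta,c\in(0,1]$ with the following property. If $\fL\in\sF$, $r\le r_0$, and $u\ge0$ is a supersolution for $\fL^r$ in $B_R$ with $|B_R\setminus\{u>1\}|\le\delta$, then $u\ge c$ in $B_{1/8}$. Then $\sF$ satisfies {\rm(W)}.
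\end{lemma}

\begin{proof}
By Lemma \ref{lem-comp}(a) we may assume $C_0=0$, and by homogeneity $\inf_{B_1}u\le1$. Let $B=B_s(z)\subset B_1$. Apply the hypothesis to $u(z+sr_0\,\cdot/R)/t$, and then apply Lemma \ref{lem-univ}(b). We find $\delta',c'\in(0,1)$ such that, for every $t>0$,
$$|B\cap\{u>t\}|>(1-\delta')|B|\quad\Longrightarrow\quad u>c't\ \text{ in }B.$$
Put $E_i:=B_1\cap\{u>(c')^{-i}\}$. Taking $B=B_1$ gives $|E_{i+1}|\le(1-\delta')|B_1|$ for $i\ge0$.

We use the ink-spots lemma \cite[Lemma 2.1]{IS}: if $E\subset F\subset B_1$ are open, $|E|\le(1-\delta')|B_1|$, and every ball $B\subset B_1$ with $|B\cap E|>(1-\delta')|B|$ lies in $F$, then $|E|\le(1-c_n\delta')|F|$. It shows that $|E_i|$ decays geometrically, and (W) follows.
\end{proof}

\subsection{H\"older continuity}

We restate (H) as a property of supersolutions. The family $\sF$ has the \emph{two-function property} (T) if there is $c>0$ such that the following holds for $\fL\in\sF$ and $0<R\le1$. If $u_1,u_2\ge0$ are supersolutions for $\fL^R$ in $B_2$ and $u_1+u_2\ge1$ in $B_1$, then one of them is at least $c$ throughout $B_1$.

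Clearly (W) implies (T), since one of the $u_i$ is at least $\frac12$ on half of $B_1$.

\begin{lemma}\label{lem-T}
The properties {\rm(H)} and {\rm(T)} are equivalent.
\end{lemma}

\begin{proof}
\emph{(T) implies (H).} By Lemma \ref{lem-comp}(a) there is $\eta_0>0$ such that (T) holds, with $c/2$ in place of $c$, when $\cM^-_{\fL^R}u_i\le\eta_0$. Normalize so that $|u|\le\frac12$ and $C_0\le\eta_0/2$, and fix $z\in B_1$. For small constants $\tau$ and $\alpha\le\ld$, we prove by induction that $\osc_{B_{\tau^i}(z)}u\le\tau^{i\alpha}$. This is trivial for $i\le0$. Assume it up to $i\ge0$ and put
$$v(x):=\tau^{-i\alpha}\Bigl(u(z+\tau^{i+1}x)-\inf_{B_{\tau^i}(z)}u\Bigr).$$
Then $0\le v\le1$ in $B_{1/\tau}$, and elsewhere the distance from $v(x)$ to $[0,1]$ is at most $|x|^\ld$. Choose $g\in C^2_b$ that dominates this distance, vanishes in $B_{1/(2\tau)}$, and satisfies $g\le C|x|^\ld$. By Lemma \ref{lem-compact}(a), $\cL g\le C\tau^\ld$ in $B_2$ for all $\cL\in\fE$.

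If $v^+-\vp$ has a global minimum at a point of $B_2$, then so does $v-(\vp-g)$. Hence, for the rescaled class, $\cM^-v^+\le C_0+C\tau^\ld\le\eta_0$ in $B_2$ once $\tau$ is small. The same holds for $(1-v)^+$. Therefore $\osc_{B_1}v\le1-c/2$, which is at most $\tau^\alpha$ for small $\alpha$.

\emph{(H) implies (T).} We insert a solution of the two extremal inequalities between $u_1$ and $\frac34-u_2$. Write $\fL$ for $\fL^R$. Replacing $u_i$ by $\min(u_i,1)$, we may assume $u_i\le1$. The functions $v_i(x):=\inf_y\{u_i(y)+j|x-y|\}$ are Lipschitz and increase to $u_i$ in $B_2$ as $j\to\infty$. For large $j$ they are supersolutions in $B_1$, by translation invariance, and $v_1+v_2>\frac34$ on $\overline B_{3/4}$, by compactness. Take $\phi\in C_c^\infty(B_{3/4})$ with $0\le\phi\le1$ and $\phi=1$ in $B_{2/3}$, and put
$$\overline g:=\phi v_1,\qquad\underline g:=\phi\bigl(\tfrac34-v_2\bigr).$$
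Then $\underline g\le\overline g\le v_1$ and $\underline g\ge\frac34-v_2-(1-\phi)$, with equality in the last two inequalities in $B_{2/3}$. Hence $\cM^-_\fL\overline g\le0$ and $\cM^+_\fL\underline g\ge-C$ in $B_{1/2}$, where $C$ is independent of $j$.

Fix $\cL_0\in\fL$ and let $P_t$ be its convolution semigroup. The map
$$u\mapsto\max\bigl(\underline g,\min(\overline g,e^{-t}P_tu)\bigr)$$
is a contraction in the supremum norm, and it preserves a common Lipschitz bound of $\underline g$ and $\overline g$. Its fixed points $u_t$ vanish outside $B_{3/4}$. So along a sequence $t\to0$ they converge uniformly to a function $u$ with $\underline g\le u\le\overline g$.

Let $u-\vp$ have a global minimum at $x\in B_{1/2}$. If $u(x)=\overline g(x)$, then $\overline g-\vp$ has one too, and $\cM^-_\fL\vp(x)\le0$. Otherwise we argue as in \cite{BaS}. After subtracting a small multiple of $|y-x|^2/(1+|y-x|^2)$ from $\vp$, the functions $u_t-\vp$ have global minima at points $x_t\to x$. There $u_t<\overline g$, so $u_t\ge e^{-t}P_tu_t$, and
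$$P_t\vp(x_t)-\vp(x_t)\le P_tu_t(x_t)-u_t(x_t)\le e^t-1.$$
Dividing by $t$ gives $\cL_0\vp(x)\le1$. Thus $\cM^-_\fL u\le1$ in $B_{1/2}$. In the same way $\cM^+_\fL u\ge-C$ in $B_{1/2}$.

By (H) there is a uniform $\tau\in(0,\frac14)$ with $\osc_{B_\tau}u\le\frac14$. So either $u\ge\frac14$ in $B_\tau$ or $u\le\frac12$ in $B_\tau$. In the first case $u_1\ge\frac14$ in $B_\tau$, and in the second $u_2\ge\frac14$ in $B_\tau$. Lemma \ref{lem-univ}(b) gives (T).
\end{proof}

\subsection{Stability of the barrier conditions}

For an integer $m\ge1$, let $\cW_m$ be the set of functions $0\le w\in C^2_c(B_m)$ with $\|w\|_{C^2}\le m$. We use two quantitative conditions on a class.
\begin{itemize}
\item[(W$_m$)] For some $N\le m$ and every weight $a$ of generation $N$ with $\int_Qa^{1/m}\ge1$, the weight $a/2$ has a barrier in $\cW_m$.
\item[(H$_m$)] For some $N\le m$ and every union $S$ of cubes of $\cD_N$, one of the weights $\frac12\one_S$ and $\frac12\one_{Q\setminus S}$ has a barrier in $\cW_m$.
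\end{itemize}
Both become weaker as $m$ grows. For (W$_m$) this follows from Jensen's inequality.

\begin{lemma}\label{lem-open}
If $\fB$ satisfies {\rm(BW)}, then some neighborhood of $\fB$ in $\fE$ satisfies {\rm(W$_m$)} for some $m$. The same is true with {\rm(BH)} and {\rm(H$_m$)}.
\end{lemma}

\begin{proof}
We first show that if $a$ has a barrier $w$ relative to $\fB$, then $2a$ has a barrier relative to a neighborhood of $\fB$. Let $S$ be a compact set containing $Q$ and $\supp w$. By Lemma \ref{lem-univ}(a) there are $\eta>0$ and $0\le w^*\in C^2_c$ with $\cL w^*\ge\eta\one_S-\one_Q$ for all $\cL\in\fE$. For $\cL\in\fB$,
$$\cL(2w+w^*)\ge\one_Q-2h_\cL(2^{-N})a+\eta\one_S.$$
By Lemma \ref{lem-compact}(b), this inequality without the last term holds on $S$ for all $\cL$ near $\fB$. Outside $S$ it holds for all $\cL\in\fE$, because $w$ vanishes there. This proves the claim. It also settles the case of (BH), where there are only finitely many weights.

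Now assume (BW). By Lemma \ref{lem-univ}(a) there is $M>1$ such that $M\one_P$ has a barrier relative to $\fE$ for each $P\in\cD_N$. This takes care of all weights with $\max a\ge2M$.

Let $a\le2M$ and $\int_Qa^p\ge1$, where $p$ is small. On each cube,
$$a^p\ge1-2^{nN}\bigl((2M)^p-1\bigr)\ge1-Cp.$$
So $|\log a|\le C$ on $Q$, with $C$ independent of $p$. Expanding $a^p=1+p\log a+O(p^2)$ gives $\int_Q\log a\ge-Cp$. Let $\tilde a$ be obtained by rounding the values of $a$ down to integer powers of $\sqrt2$. There are finitely many such $\tilde a$, and $\exp\int_Q\log(\tilde a/4)\ge\frac18$ when $p$ is small. By (BW) and the first step, $\tilde a/2$ has a barrier relative to a neighborhood of $\fB$, and this is also a barrier for $a/2$. Only finitely many barriers and neighborhoods have been used, so we can take $m$ large.
\end{proof}

\subsection{Superposition of barriers}

We measure the absolutely continuous part of an operator by
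$$\beta(\cL):=\int_{\R^n}\min(k_\cL,1)\,e^{-|y|}\,dy.$$
Note that $\beta(\cL_j)\to0$ if and only if $k_{\cL_j}\to0$ locally in measure.

\begin{prop}\label{prop-tree}
Let $m\ge1$.
\begin{enumerate}[(a)]
\item If $\{\cL\in\fL^r:\beta(\cL)\le1/m\}$ satisfies {\rm(W$_m$)} for all $\fL\in\sF$ and $r\le1/m$, then $\sF$ satisfies {\rm(W)}.
\item If $\fL^r$ satisfies {\rm(H$_m$)} for all $\fL\in\sF$ and $r\le1/m$, then $\sF$ satisfies {\rm(H)}.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\fL\in\sF$ and $r\le1/m$, and rename $\fL^r$ as $\fL$. The hypothesis now applies to $\fL^s$ for every $s\le1$. All constants below depend only on $n,\ld$ and $m$.

\smallskip
\emph{Step 1: a telescoping sum.} Put $s_0:=1$ and $s_{i+1}:=2^{-N_i}s_i$, where $N_i$ is the integer that the hypothesis provides for $\fL^{s_i}$. Let $\cG_i$ be the collection of dyadic subcubes of $Q$ of side $s_i$. The \emph{children} of $P\in\cG_i$ are the cubes of $\cG_{i+1}$ inside it.

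Suppose that we are given $J\ge1$ and numbers $c_P\in[0,1]$ for $P\in\cG_0\cup\dots\cup\cG_J$. For $P\in\cG_i$ with $i<J$ and $c_P>0$, the ratios $c_{P'}/c_P$ over the children $P'$ define a weight $a_P$ of generation $N_i$, once $P$ is mapped onto $Q$. Suppose that each $a_P/2$ has a barrier $w_P\in\cW_m$ relative to the class that the hypothesis attaches to $\fL^{s_i}$. Define
$$\Phi_i(x):=2^{-i}\sum_{P\in\cG_i,\ c_P>0}c_P\,w_P\Bigl(\frac{x-x_P}{s_i}\Bigr),\qquad\Phi:=\sum_{i<J}\Phi_i.$$
The supports in each $\Phi_i$ have bounded overlap. Hence $0\le\Phi\le C$ for every $J$, and $\Phi\in C^2_c(B_{m+n})$.

Fix $\cL\in\fL$ and put
$$T_i:=2^{-i}h_\cL(s_i)\sum_{P\in\cG_i}c_P\one_P.$$
In case (a), call $i$ \emph{exceptional} if $\beta(\cL^{s_i})>1/m$. In case (b) no index is exceptional. If $i$ is not exceptional, then \eqref{eq-scale} and \eqref{eq-barrier} give $\cL\Phi_i\ge T_i-T_{i+1}$.

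Let $U_i$ be the set of points within distance $(m+n)s_i$ of the center of some $P\in\cG_i$ with $c_P>0$. For every $i$ we have $\cL\Phi_i\ge-C2^{-i}h_\cL(s_i)\one_{U_i}$ and $T_i\le2^{-i}h_\cL(s_i)\one_{U_i}$. Summing over $i$ and using \eqref{eq-w0}, we obtain
\begin{equation}\label{eq-tele}
\cL(\Phi+c_Qw_0)\ge-T_J-C\sum_{i\ \rm exceptional}2^{-i}h_\cL(s_i)\one_{U_i}.
\end{equation}

\smallskip
\emph{Step 2: proof of (a).} There are $R_1,b>0$ such that
\begin{equation}\label{eq-ac}
\beta(\tilde\cL)>1/m\quad\Longrightarrow\quad|\{y\in B_{R_1}:k_{\tilde\cL}(y)>b\}|\ge b.
\end{equation}
Put $R_2:=R_1+m+2n$ and $R:=R_2+n$. We verify the hypothesis of Lemma \ref{lem-growth}. Let $u\ge0$ be a supersolution in $B_R$ with $|B_R\setminus\{u>1\}|\le\delta$. Choose a compact set $F\subset B_R\cap\{u>1\}$ such that $E:=B_R\setminus F$ has measure at most $2\delta$. If $\delta$ is small, the Hardy--Littlewood maximal inequality gives a compact set $F'\subset F\cap Q$ with $|F'|\ge\frac12$ and
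\begin{equation}\label{eq-dens}
|E\cap B_{R_2s}(z)|\le\tfrac b2\,s^n\qquad\text{for all }z\in F'\text{ and }s>0.
\end{equation}
We take
$$c_P:=\Bigl(\frac{|F'\cap P|}{|P|}\Bigr)^m.$$
Then $\int_Qa_P^{1/m}=1$, so the barriers of Step 1 exist by (W$_m$). Also $c_Q\ge2^{-m}$. Choose $J$ so large that every cube of $\cG_J$ that meets $F'$ lies in $\{u>1\}$. Choose $\chi\in C_c^\infty(B_R\cap\{u>1\})$ with $0\le\chi\le1$ and $\chi=1$ on $F$.

Let $\cL\in\fL$, with L\'evy measure $K$, and let $x$ be a point with $u(x)\le1$. Then $T_J(x)=0$ and $\cL\chi(x)\ge2K(F-x)$. Suppose that $i$ is exceptional and $x\in U_i$. There is $z\in F'$ with $B_{R_1s_i}(x)\subset B_{R_2s_i}(z)\subset B_R$. So \eqref{eq-ac} and \eqref{eq-dens} give $K(F-x)\ge\frac12b^2h_\cL(s_i)$. Therefore \eqref{eq-tele} yields
$$\cL(\Phi+c_Qw_0)(x)\ge-C\,\cL\chi(x).$$
For a small $c_1>0$, the function $\Psi:=\frac12\chi+c_1(\Phi+c_Qw_0)$ thus satisfies $\Psi\le1$ and $\cM^-_\fL\Psi\ge0$ on $\{u\le1\}$. By Lemma \ref{lem-comp}(b), $u\ge\Psi\ge c_12^{-m}w_0$. Lemma \ref{lem-growth} now gives (W).

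\smallskip
\emph{Step 3: proof of (b).} Let $u_1,u_2\ge0$ be supersolutions with $u_1+u_2\ge1$ in $B_{m+n}$. The open sets $B_{m+n}\cap\{u_\ell>\frac13\}$, $\ell=1,2$, cover $\overline Q$. For large $J$ we can therefore give each cube of $\cG_J$ a color $\ell\in\{1,2\}$ such that $u_\ell>\frac13$ on it.

We color the larger cubes by backward induction. Let $P\in\cG_i$, and let $S_\ell\subset Q$ correspond to the union of its children of color $\ell$. By (H$_m$), one of the weights $\frac12\one_{S_\ell}$ has a barrier in $\cW_m$ relative to $\fL^{s_i}$. We give $P$ such a color $\ell$.

Now let $\ell$ be the color of $Q$. Put $c_P:=1$ if $P$ has color $\ell$, and $c_P:=0$ otherwise. Step 1 applies, and $T_J=0$ on $\{u_\ell\le\frac13\}$. For small $c_1$, the function $\Psi:=c_1(\Phi+w_0)$ is at most $\frac13$. By \eqref{eq-tele} and Lemma \ref{lem-comp}(b), $u_\ell\ge c_1w_0$. After rescaling, Lemma \ref{lem-univ}(b) gives (T), and Lemma \ref{lem-T} gives (H).
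\end{proof}

\section{Necessity of the barrier conditions}\label{sec-nec}

\subsection{Construction of barriers}

The estimates give barriers directly, but with a large constant in place of $\frac18$. The point of the next proof is that $N$ disjoint scales together gain a factor $N$. Put $r_*:=1/(2\sqrt n)$.

\begin{prop}\label{prop-nec}
Suppose that $\sF$ satisfies {\rm(W)}. Then there is $N$ such that {\rm(BW)} holds with this $N$ for all nonempty classes $\fL^r$ with $\fL\in\sF$ and $r\le r_*$. The barrier for a weight $a$ can be taken with support in $B_{5\sqrt n}$ and with $C^3$ norm at most $C(1+\max a)$, where $C$ is independent of $\fL$ and $r$. The same is true with {\rm(H)} and {\rm(BH)}.
\end{prop}

\begin{proof}
Rename $\fL^r$ as $\fL$. The assumed estimate then holds for $\fL$ in balls of radius up to $2\sqrt n$. In Steps 1--4 the constants $c$ and $C$ do not depend on $N$.

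We use a regularized maximum. Let $\vartheta$ be smooth, even and convex, with $\vartheta(z)=|z|/2$ for $|z|\ge1$, and put
$$M_\eta(s,t):=\frac{s+t}2+\eta\,\vartheta\Bigl(\frac{s-t}\eta\Bigr).$$
Then $\max(s,t)\le M_\eta(s,t)\le\max(s,t)+\eta$, and $M_\eta=\max$ when $|s-t|\ge\eta$. The two partial derivatives of $M_\eta$ are nonnegative and add up to $1$. By convexity,
\begin{equation}\label{eq-max}
\cL M_\eta(w_1,w_2)\ge\partial_1M_\eta\,\cL w_1+\partial_2M_\eta\,\cL w_2.
\end{equation}

Let $\ep:=2^{-N}$, and let $a$ be a weight of generation $N$. Let $a^\circ$ equal $a$ on the middle halves $\frac12P'$ of the cubes $P'\in\cD_N$, and $0$ elsewhere. For a dyadic cube $P\subset Q$ of side $\ell\ge\ep$, put $P^*:=B_{4\sqrt n\,\ell}(x_P)$. Call $w$ \emph{admissible for $P$} if $0\le w\in C^2_c(P^*)$ and
$$\cL w\ge-h_\cL(\ep)\,a^\circ\one_P\qquad\text{for all }\cL\in\fL.$$
Let $V_P$ be the supremum of all admissible functions. It is lower semicontinuous. Lemma \ref{lem-comp}(b), with $u=0$, shows that $V_P\le C\ep^{-2}\max a$. Since admissible functions can be added,
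\begin{equation}\label{eq-add}
V_P\ge\sum_iV_{P_i}\qquad\text{for disjoint dyadic cubes }P_i\subset P.
\end{equation}
By Lemma \ref{lem-univ}(a) and \eqref{eq-scale}, $V_{P'}\ge ca$ on each $P'\in\cD_N$. Hence
\begin{equation}\label{eq-base}
V_P\ge ca\qquad\text{on }P.
\end{equation}

\smallskip
\emph{Step 1: $V_P$ is a supersolution in $P^*$.} If $w_1$ and $w_2$ are admissible, then so is $M_\eta(w_1,w_2)-M_\eta(0,0)$, by \eqref{eq-max}. A covering argument therefore shows:
\begin{equation}\label{eq-dir}
\begin{gathered}
\text{if $f$ is continuous and $f<V_P$ on a compact set,}\\
\text{then $f<w$ on that set for some admissible $w$.}
\end{gathered}
\end{equation}
Suppose that $\vp\le V_P$, with equality at $x\in P^*$, and that $\cM^-_\fL\vp(x)>0$. Subtract a small multiple of $|y-x|^2/(1+|y-x|^2)$ from $\vp$. By Lemma \ref{lem-compact}(b), we then find a ball $B\Subset P^*$ centered at $x$ and $\eta>0$ such that $\cM^-_\fL\vp\ge0$ in $B$ and $\vp\le V_P-4\eta$ outside $B$.

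By \eqref{eq-dir}, and since $V_P=0$ outside $P^*$, there is an admissible $w$ with $w>\vp+3\eta$ outside $B$. The function $M_\eta(w,\vp+2\eta)$ equals $w$ outside $B$, and it is admissible by \eqref{eq-max}. Its value at $x$ exceeds $V_P(x)$, a contradiction.

\smallskip
\emph{Step 2: the gain under {\rm(W)}.} For $x\in Q$ and $1\le j\le N$, consider the cube of $\cD_j$ that contains $x$. Let $P_j(x)$ be its neighbor in the first coordinate direction that has the same dyadic parent. The cubes $P_1(x),\dots,P_N(x)$ are disjoint, and $x\in3P_j(x)$.

Let $G_P(f):=\exp\bigl(|P|^{-1}\int_P\log f\bigr)$. By Step 1, (W), Jensen's inequality and \eqref{eq-base},
\begin{equation}\label{eq-geo}
\inf_{3P}V_P\ge c\,G_P(V_P)\ge c\,G_P(a).
\end{equation}
Together with \eqref{eq-add}, this gives
$$V_Q(x)\ge c\sum_{j=1}^NG_{P_j(x)}(a)\ge cN\prod_{j=1}^NG_{P_j(x)}(a)^{1/N}.$$
For each $j$ we have $\int_Q\log G_{P_j(x)}(a)\,dx=\int_Q\log a$. Hence $G_Q(V_Q)\ge cN\,G_Q(a)$. If $G_Q(a)\ge\frac18$, the first inequality in \eqref{eq-geo} yields
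\begin{equation}\label{eq-gain}
V_Q\ge cN\qquad\text{on }3Q.
\end{equation}

\smallskip
\emph{Step 3: the gain under {\rm(H)}.} Let $V^1_P$ and $V^2_P$ belong to the weights $\frac18\one_S$ and $\frac18\one_{Q\setminus S}$. By \eqref{eq-base}, $V^1_P+V^2_P\ge c$ on $P$. Apply (T) in the ball inscribed in $P$, and then Lemma \ref{lem-univ}(b). We find that one of the two functions is at least $c$ on $3P$. So \eqref{eq-add}, applied to the cubes $P_j(x)$, gives $V^1_Q+V^2_Q\ge cN$ on $Q$. Using (T) and Lemma \ref{lem-univ}(b) once more, we obtain \eqref{eq-gain} for one of the two weights.

\smallskip
\emph{Step 4: from height to a barrier.} Let $\zeta:=\zeta_{4\sqrt n}$, and fix $N$ so large that $cN>\sup\zeta+2$ in \eqref{eq-gain}. By \eqref{eq-dir} there is an admissible $w$ for $Q$ with $w>\sup\zeta+2$ on $2Q$. Put
$$w':=M_1(w-\zeta-1,0).$$
Then $0\le w'\in C^2_c(Q^*)$. The derivative $\partial_1M_1$ equals $1$ on $2Q$ and vanishes outside $\supp w$. So \eqref{eq-max} gives
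$$\cL w'\ge\one_{2Q}-h_\cL(\ep)\,a^\circ\qquad\text{for all }\cL\in\fL.$$
Finally, convolve $w'$ with a mollifier supported in $B_{\ep/4}$. The result is a barrier for $a$. Since $w'\le1+C\ep^{-2}\max a$ and $N$ is now fixed, it satisfies the stated bounds.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-W}]
By Lemma \ref{lem-compact}, if $\fB$ is the singular blow-up along $(\fL_j,r_j)$, then $\fB^s$ is the singular blow-up along $(\fL_j,sr_j)$, for every $s>0$.

\emph{(c) implies (a).} We show that the hypothesis of Proposition \ref{prop-tree}(a) holds for some $m$. If not, there are $\fL_m\in\sF$ and $r_m\le1/m$ such that
$$\mathfrak A_m:=\{\cL\in\fL_m^{r_m}:\beta(\cL)\le1/m\}$$
fails (W$_m$). Along a subsequence, the sets $\{(\cL,\beta(\cL)):\cL\in\fL_m^{r_m}\}$ converge in the Hausdorff distance to a compact set $Z$. The singular blow-up along this subsequence is $\fB=\{\cL:(\cL,0)\in Z\}$. Every neighborhood of $\fB$ contains $\mathfrak A_m$ for all large $m$ in the subsequence. By (c) and Lemma \ref{lem-open}, these classes $\mathfrak A_m$ satisfy (W$_m$), a contradiction.

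\emph{(a) implies (c) and (b).} Fix a weight $a$ as in (BW). By Proposition \ref{prop-nec}, its barriers relative to $\fL_j^{r_j}$ have a subsequence that converges in $C^2$. By Lemma \ref{lem-compact}(b), the limit is a barrier relative to the blow-up. So every singular blow-up $\fB$ satisfies (BW), with the same $N$ and the same bounds for the barriers. In particular this holds for all the classes $\fB^s$. Passing to the limit once more, we see that every singular blow-up of $\fB$ satisfies (BW). The implication already proved shows that $\fB$ satisfies (W).

\emph{(b) implies (c).} If $\fB$ is a singular blow-up, then so is $\fB^{1/r_*}$. Apply Proposition \ref{prop-nec} to this class, with $r=r_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-H}]
Repeat the previous proof with blow-ups in place of singular blow-ups and with $\mathfrak A_m:=\fL_m^{r_m}$, using Proposition \ref{prop-tree}(b). When passing to the limit in (BH) for a given $S$, first take a subsequence along which the same one of the two weights has a barrier.
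\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-open}]
Each estimate implies its barrier condition, by Proposition \ref{prop-nec}. Conversely, let $\fU$ be the neighborhood given by Lemma \ref{lem-open}. Proposition \ref{prop-tree} applies to the family in the statement, and this family contains $\fB$.
\end{proof}

\section{Uniform regularity estimates for regularly varying measures}\label{sec-RV}

\subsection{Stable operators}

Fix $\sm\in(0,2]$, and let $\fS_\sm$ be the class of all operators in $\fE$ whose symbol is homogeneous of degree $\sm$. In this subsection constants depend only on $n,\ld$ and $\sm$.

\begin{prop}\label{prop-stable}
The class $\fS_\sm$ satisfies {\rm(W)}.
\end{prop}

For $\theta\in S^{n-1}$, let $D_\theta$ be the L\'evy operator with symbol $|\theta\cdot\xi|^\sm$. Thus $D_\theta=\partial_{\theta\theta}$ if $\sm=2$, and $D_\theta u(x)=c_\sm\int_0^\infty\mu(u,x,t\theta)\,t^{-1-\sm}dt$ otherwise. Every element of $\fS_\sm$ has the form $\cL_\omega:=\int D_\theta\,\omega(d\theta)$ for a finite measure $\omega$; see \cite[Section 14]{Sa}. The set $\Omega$ of all $\omega$ with $\cL_\omega\in\fE$ is convex and weakly compact. For $\omega\in\Omega$ we have $h_{\cL_\omega}(r)=r^{-\sm}$, and Property \ref{hypo-E} gives $\psi_{\cL_\omega}(\xi)\ge c|\xi|^\sm$. The weak topology of $\Omega$ is induced by the Hilbert norm
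$$\|\omega\|^2:=\sum_i2^{-i}\Bigl(\int f_i\,d\omega\Bigr)^2,$$
where $(f_i)$ is dense in the unit ball of $C(S^{n-1})$.

We argue by duality. Let $\pi$ be a finite positive measure on $\R^n\times\Omega$ such that
\begin{equation}\label{eq-adj}
\int\cL_\omega w(x)\,d\pi(x,\omega)\le0\qquad\text{for all }0\le w\in C^2_c(B_{3\sqrt n}).
\end{equation}
Assume that its first marginal $\rho$ has a bounded density. Testing with the rescaled function of Lemma \ref{lem-univ}(a) gives
\begin{equation}\label{eq-doub}
\rho(P)\le C\rho(\tfrac12P)\qquad\text{for all dyadic cubes }P\subset Q.
\end{equation}
If $\rho(P)>0$, let $\omega_P\in\Omega$ be the mean of $\omega$ over $P\times\Omega$ with respect to $\pi$. Given $\Theta>1$, let $\cC(P)$ be the collection of maximal dyadic cubes $P'\subset P$ with $\rho(P')/|P'|>\Theta\rho(P)/|P|$.

The next lemma says that $\rho$ cannot concentrate unless the mean operator changes. It is a quantitative form of the argument in \cite{Al,DR}.

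\begin{lemma}\label{lem-stop}
There are $\Theta>1$ and $\eta>0$ such that, for every dyadic cube $P\subset Q$ with $\rho(P)>0$,
$$\rho\Bigl(P\setminus\bigcup\cC(P)\Bigr)+\sum_{P'\in\cC(P)}\rho(P')\,\|\omega_{P'}-\omega_P\|^2\ge\eta\,\rho(P).$$
\end{lemma}

\begin{proof}
By scaling we may assume that $P=Q$ and $\rho(Q)=1$. We only use \eqref{eq-doub} and test functions supported in $Q$. Write $\cL_0:=\cL_{\omega_Q}$, and let $\psi_0$ and $P_t$ be its symbol and semigroup. Suppose that the inequality fails. We shall choose a large $T\ge2$, then a large $\Theta$, and then a small $\eta$.

The cubes $P'\in\cC(Q)$ have total volume at most $1/\Theta$, and $\rho(P')\le2^n\Theta|P'|$. Let $\cC'\subset\cC(Q)$ be finite. Take $f\in C^\infty_c$ with $0\le f\le1$ and $|\supp f|\le CT^n/\Theta$, such that $f=1$ within distance $T\diam P'$ of each $P'\in\cC'$.

\smallskip
\emph{Step 1: kernel estimates.} Put $\ep:=\sm/4$, $\|g\|_{(s)}:=\int(1+|x|)^s|g|\,dx$ and $g_j:=2^{jn}g(2^j\cdot)$. Let $\phi$ be a Schwartz function with $\hat\phi$ compactly supported and equal to $1$ near $0$, and let $\gamma:=\phi_1-\phi$. Let $\tilde\gamma$ be a Schwartz function whose Fourier transform is supported in an annulus and equals $1$ on $\supp\hat\gamma$. Define
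$$G:=\int_0^\infty P_t\tilde\gamma\,dt,\qquad R_\theta:=G*D_\theta\gamma.$$
Then $\hat G=1/\psi_0$ on $\supp\hat\gamma$. We have $\|P_t\tilde\gamma\|_{L^2}\le Ce^{-ct}$. We also have $\|P_t\tilde\gamma\|_{(2\ep)}\le C(1+t)$, because $\sm$-stable laws have moments of order $\sm/2$. Splitting the integral at $|x|=e^{c't}$, with $c'$ small, shows that $\|P_t\tilde\gamma\|_{(\ep)}$ decays exponentially. So $\|G\|_{(\ep)}\le C$.

For a fixed Schwartz function $g$, the norm $\|\mu(g,\cdot,t\theta)\|_{(\ep)}$ is at most $C\min(t^2,t^\ep)$. Likewise
$$\|\mu(g,\cdot,t\theta)-\mu(g,\cdot,t\theta')\|_{(\ep)}\le C\min(t^2,t^{2\ep})\,|\theta-\theta'|^\ep.$$
We apply this to $\gamma$ and $\nabla\gamma$; for $\sm=2$ the resulting bounds are obvious. With $[R]:=\|R\|_{(\ep)}+\|\nabla R\|_{(\ep)}$, we get
\begin{equation}\label{eq-R}
[R_\theta]\le C,\qquad[R_\theta-R_{\theta'}]\le C|\theta-\theta'|^\ep.
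\end{equation}
For any $R$, any $y\ne0$ and any $T\ge2$,
\begin{equation}\label{eq-Hor}
\sum_{j\ge0}\int_{|z|\ge T|y|}|R_j(z+y)-R_j(z)|\,dz\le C[R]\sum_{j\ge0}\frac{\min(1,2^j|y|)}{(1+T2^j|y|)^\ep}\le C[R]\,T^{-\ep}.
\end{equation}
If $\hat R$ is supported in $\supp\hat\gamma$, the operator $f\mapsto\sum_{j\ge0}R_j*f$ has norm at most $C[R]$ on $L^2$. By \eqref{eq-Hor} it satisfies H\"ormander's condition. By the Calder\'on--Zygmund theorem \cite[Chapter II]{St}, its norm on $L^p$ is at most $C_p[R]$ for $1<p<\infty$.

\smallskip
\emph{Step 2: the test function.} Let
$$v:=\sum_{j\ge0}2^{-j\sm}(G*\gamma)_j*f\in C^2_b.$$
Then
$$-\cL_0v=f-\phi*f,\qquad D_\theta v=\sum_{j\ge0}(R_\theta)_j*f.$$
The $j$-th term of $v$ is at most $C2^{-j\sm}\min(1,2^{jn}\|f\|_{L^1})$, and its gradient is at most $2^j$ times this bound. Hence $\|v\|_{C^{0,\sm/2}}+\|\phi*f\|_{L^\infty}$ tends to $0$ as $\Theta\to\infty$ with $T$ fixed.

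Let $g(x)$ be the norm of $\theta\mapsto D_\theta v(x)$ in $C^{\ep/2}(S^{n-1})$, and fix $p>4n/\ep$. By \eqref{eq-R}, the $L^p$ bounds of Step 1 and the embedding $W^{3\ep/4,p}(S^{n-1})\subset C^{\ep/2}(S^{n-1})$,
\begin{equation}\label{eq-g}
\|g\|_{L^p}^p\le C\|f\|_{L^p}^p\le CT^n/\Theta.
\end{equation}
Since $R_\theta$ has mean zero, we may replace $f$ by $f-1$ in the formula for $D_\theta v$. Then \eqref{eq-Hor} gives
\begin{equation}\label{eq-oscv}
|\cL_\omega v(x)-\cL_\omega v(x')|\le CT^{-\ep}\qquad\text{for }x,x'\in P'\in\cC'\text{ and }\omega\in\Omega.
\end{equation}

Fix $\vp\in C^\infty_c(\operatorname{int}Q)$ with $0\le\vp\le1$ and $\vp=1$ on $\frac12Q$. Use $w:=\vp\cdot(\sup|v|-v)$ in \eqref{eq-adj}. Outside $Q$ we have $\cL_\omega w\ge0$. In $Q$ the product rule gives $\cL_\omega w=-\vp\cL_\omega v+O(\|v\|_{C^{0,\sm/2}})$. Therefore
\begin{equation}\label{eq-test}
\int\vp\,(-\cL_\omega v)\,d\pi\le C\|v\|_{C^{0,\sm/2}}.
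\end{equation}

\smallskip
\emph{Step 3: a lower bound for the same integral.} Let $d$ be the distance on $\Omega$ given by the dual norm of $C^{\ep/2}(S^{n-1})$. For $P'\in\cC'$ choose $x'\in P'$ such that $g_{P'}:=g(x')$ satisfies $g_{P'}^p\le|P'|^{-1}\int_{P'}g^p$. By \eqref{eq-g},
$$\sum_{P'\in\cC'}\rho(P')\,g_{P'}^p\le CT^n.$$
Use \eqref{eq-oscv}, the bound $\diam P'\le C\Theta^{-1/n}$, and the linearity of $\cL_\omega$ in $\omega$. Since $f(x')=1$, we obtain
\begin{multline*}
\int_{P'\times\Omega}\vp\,(-\cL_\omega v)\,d\pi\ge\int_{P'}\vp\,d\rho\\
-C\rho(P')\Bigl(T^{-\ep}+\|\phi*f\|_{L^\infty}+\Theta^{-1/n}(1+g_{P'})+d(\omega_{P'},\omega_Q)\,g_{P'}\Bigr).
\end{multline*}
Both $d$ and $\|\cdot\|$ induce the topology of the compact set $\Omega$. So for every $t>0$ there is $C_t$ with $d(\omega,\omega')^2\le t+C_t\|\omega-\omega'\|^2$. By H\"older's inequality,
$$\sum_{P'\in\cC'}\rho(P')\,d(\omega_{P'},\omega_Q)\,g_{P'}\le C(t+C_t\eta)^{1/2}\,T^{n/p}.$$

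On the rest of $Q$ we use $|\cL_\omega v|\le Cg$. The set $Q\setminus\bigcup\cC(Q)$ has $\rho$-measure at most $\eta$, and the density of $\rho$ is at most $\Theta$ there. By \eqref{eq-g}, the integral of $g$ over this set is at most $C\eta^{1-1/p}T^{n/p}$. The cubes of $\cC(Q)\setminus\cC'$ contribute as little as we wish if $\cC'$ is large, because $\rho$ has a bounded density and \eqref{eq-g} does not depend on $\cC'$.

Comparing with \eqref{eq-test}, we conclude that
$$\rho(\tfrac12Q)\le CT^{-\ep}+e_1(T,\Theta)+e_2(T,\eta).$$
Here, for fixed $T$, $e_1\to0$ as $\Theta\to\infty$ and $e_2\to0$ as $\eta\to0$. For a suitable choice of $T$, $\Theta$ and $\eta$, this contradicts \eqref{eq-doub}.
\end{proof}

\begin{lemma}\label{lem-Ainf}
There is $\delta>0$ such that $\rho(E)\le\frac12\rho(Q)$ for all Borel sets $E\subset Q$ with $|E|\le\delta$.
\end{lemma}

\begin{proof}
We may assume $\rho(Q)=1$. Put $\cC_0:=\{Q\}$ and $\cC_{i+1}:=\bigcup_{P\in\cC_i}\cC(P)$, and let $E_i$ be the union of the cubes in $\cC_i$. Add the inequalities of Lemma \ref{lem-stop} over all cubes of all $\cC_i$.

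The first terms add up to at most $1$, since the sets involved are disjoint. For the second terms, take the conditional expectations of $\omega$ under $\pi|_{Q\times\Omega}$ with respect to the $\sigma$-algebras generated by $\cC_0\cup\dots\cup\cC_i$. They form a bounded martingale in a Hilbert space, and its $i$-th increment equals $\omega_{P'}-\omega_P$ on $P'\in\cC(P)$, $P\in\cC_i$. By orthogonality, the second terms add up to at most $\sup_\Omega\|\omega\|^2$.

Hence $\sum_i\rho(E_i)\le C$. Since the sets $E_i$ decrease, $\rho(E_i)\le C/i$. On $Q\setminus E_i$ the density of $\rho$ is at most $(2^n\Theta)^i$. So $\rho(E)\le C/i+(2^n\Theta)^i\delta$. Choose first $i$ and then $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-stable}]
We use Lemma \ref{lem-growth}. Let $B:=B_{4\sqrt n}$, and let $u\ge0$ be a supersolution in $B$ with $|B\setminus\{u>1\}|\le\delta/2$. Choose $\chi\in C_c(B\cap\{u>1\})$ with $0\le\chi\le1$ and $|Q\setminus\{\chi=1\}|\le\delta$. Fix a continuous function $\chi_0$ with $\one_{B_{1/4}}\le\chi_0\le\one_Q$. We claim that for every $\eta\in(0,1)$ there is $0\le w\in C^2_c(B)$ with
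\begin{equation}\label{eq-HB}
\cL_\omega w>\chi_0-2\chi-\eta\qquad\text{on }\overline B\times\Omega.
\end{equation}

If not, the Hahn--Banach theorem in $C(\overline B\times\Omega)$ gives a probability measure $\pi$ such that $\int(\cL_\omega w+2\chi-\chi_0+\eta)\,d\pi\le0$ for all such $w$. Since these $w$ form a cone, we get $\int\cL_\omega w\,d\pi\le0$ and $2\int\chi\,d\pi+\eta\le\int\chi_0\,d\pi$. Mollify $\pi$ in $x$ at a small scale. The new measure satisfies \eqref{eq-adj}, and its first marginal $\rho$ has a bounded density. It still satisfies $2\int\chi\,d\rho<\int\chi_0\,d\rho\le\rho(Q)$. This contradicts Lemma \ref{lem-Ainf} and proves the claim.

By \eqref{eq-HB} and Lemma \ref{lem-comp}(b), applied to the supersolution $0$, we have $w\le C$. So $\Psi:=c_1(w+w_0)\le1$ for a uniform $c_1\in(0,1)$. Where $\Psi>u$ we have $\chi=0$, and hence $\cL_\omega\Psi\ge-\eta$ by \eqref{eq-w0} and \eqref{eq-HB}. Lemma \ref{lem-comp}(b) gives $u\ge c_1w_0-\eta\zeta_{4\sqrt n}$. Let $\eta\to0$.
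\end{proof}

\subsection{Proof of Theorem \ref{thm-RV}}

Let $\fB$ be a nonempty singular blow-up along $(\fL_{\sm_j},r_j)$. Passing to a subsequence can only enlarge $\fB$, so we may assume that $\sm_j\to\sm\in[0,2]$. We show that $\sm>0$ and $\fB\subset\fS_\sm$.

Let $\cL\in\fB$ be the limit of $\cL_j^{r_j}$, where $\cL_j=\cL_j'+\cL_j''\in\fL_{\sm_j}$. Rescale both summands with the factor $h_{\cL_j}(r_j)$. Denote their symbols by $\psi_j'$ and $\psi_j''$, and let $k_j$ be the density of the first.

By the definition of a singular blow-up, $k_j\to0$ locally in measure. By Property \ref{hypo-R}(a), the $k_j$ are uniformly integrable on every annulus. By Lemma \ref{lem-compact}(a), their tails are uniformly small. Hence $\int_{|y|>s}k_j\,dy\to0$ for every $s>0$. It follows that, along a subsequence,
$$\psi_j'(\xi)\to\langle A'\xi,\xi\rangle,\qquad A':=\lim_{j\to\infty}\int_{B_1}y\otimes y\,k_j\,dy.$$
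Property \ref{hypo-R}(b) gives $\tr A'\le\Lambda s^{(2-\sm)/2}$ for every $s\in(0,1]$. So $A'=0$ unless $\sm=2$.

The functions $\psi_j''$ then converge as well. By Property \ref{hypo-R}(c), their limit is homogeneous of degree $\sm$. Thus $\psi_\cL$ is homogeneous of degree $\sm$ in all cases. It is continuous, vanishes at $0$ and is not identically zero, so $\sm>0$.

By Proposition \ref{prop-stable}, $\fB$ satisfies (W). Theorem \ref{thm-W} gives (W) for the family $\{\fL_\sm\}$, and Lemma \ref{lem-T} gives (H). The family is determined by $n,\ld,\Lambda$ and $\kappa$, and so are the constants.\qed

\appendix

\section{An elliptic class without H\"older estimates}\label{sec-example}

\begin{prop}
For $n=1$ and some $\ld>0$, there is a class that satisfies neither {\rm(H)} nor {\rm(W)}.
\end{prop}

\begin{proof}
In $\R/\Z$, measured in units of $1/100$, let
$$I_1:=(1,14)\cup(16,49)\cup(69.5,70.5),\qquad I_2:=(14.5,15.5)\cup(51,69)\cup(71,99).$$
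These sets have disjoint closures, and $I_\ell+I_\ell=\R/\Z$ for $\ell=1,2$. So for each $t$ and $\ell$ there is $s$ with $t\pm s\in I_\ell$. By compactness there is an integer $M$ such that $s$ can always be taken in $\Sigma:=\{1/M,2/M,\dots,1\}$. Choose smooth $1$-periodic functions $g_\ell\ge\frac14$ with $g_\ell=\frac14$ on $I_\ell$ and $g_1g_2\ge16$.

Let $\Lambda$ be large, and let $b$ be a large multiple of $M$ with $b^2\ge\Lambda$. Let $\fL$ consist of the normalized multiples of the operators
$$\cL u(x)=\sum_{i\in\Z}\sum_{s\in\Sigma}a_{i,s}\,2^i\mu(u,x,sb^{-i}),\qquad1\le a_{i,s}\le\Lambda.$$
These have Property \ref{hypo-E}, with order $\log2/\log b$, and $h_\cL(1)\ge1$. For $g=g_\ell$ and $J\ge1$ we use the Riesz-type products
$$U_j(x):=\prod_{i=0}^jg(b^ix),\qquad u_\ell:=\sum_{j=0}^J2^{-j}U_j.$$
Below, constants depend only on $g_1$, $g_2$ and $M$.

Jumps with $i<0$ are integers and do not change $u_\ell$. Let $y=sb^{-i}$ with $i\ge0$. If $j<i$, then $|\mu(U_j,x,y)|\le Cb^{2(j-i)}U_j(x)$. If $j\ge i$, the factors of $U_j$ with index larger than $i$ are unchanged by the jump, so
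$$U_j(x\pm y)=U_j(x)\,\frac{g(b^ix\pm s)}{g(b^ix)}\,\bigl(1+O(1/b)\bigr).$$

Fix $x$, and let $\Gamma$ be the set of $i\in\{0,\dots,J\}$ with $g(b^ix)\ge\frac12$. For $i\in\Gamma$ choose $s\in\Sigma$ with $b^ix\pm s\in I_\ell$, and put $a_{i,s}:=\Lambda$. For this jump and large $b$, we have $\mu(U_j,x,y)\le-\frac12U_j(x)$ for all $j\ge i$. Let all other coefficients be $1$. Since $\Lambda\le b^2$,
$$\cL u_\ell(x)\le C\sum_{j=0}^JU_j(x)-\frac\Lambda2\sum_{i\in\Gamma}U_i(x).$$
For $j\notin\Gamma$ we have $U_j\le\frac12U_{j-1}$ at $x$, where $U_{-1}:=1$. Hence $\sum_jU_j\le1+2\sum_{i\in\Gamma}U_i$. Taking $\Lambda\ge4C$, we get $\cM^-_\fL u_\ell\le C$ in $\R$, for every $J$.

For large $b$, each $I_\ell$ contains a point $x_\ell\in(0,1)$ with $bx_\ell=x_\ell$ in $\R/\Z$, and there $u_\ell(x_\ell)\le1$. On the other hand, $u_1u_2\ge4^{-J}16^{J+1}$, so $u_1+u_2\ge2^J$ everywhere. Letting $J\to\infty$, the supersolutions $2^{-J}(u_\ell+C\zeta_2)$ contradict (T). By Lemma \ref{lem-T}, (H) fails, and therefore so does (W).
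\end{proof}

\end{document}
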